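\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ass}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\head}[1]{\medskip\noindent{\bf #1 }\nopagebreak}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Sublinear rank]{Affine invariant submanifolds of sublinear rank in strata with few zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

\head{General context.} The orbit closures of the $GL(2,\bR)$ action on a stratum of translation surfaces are the affine invariant submanifolds, which are cut out locally by real linear equations on periods \cite{EM,EMM}. Their classification is a central open problem. The basic measure of their size is rank, an integer between $1$ and the genus $g$. Branched covers of the surfaces in a stratum give examples of every rank, and Mirzakhani conjectured that in rank at least two there are no others. This fails in rank two \cite{MMW,EMMW}. Whether it holds in rank at least three is open \cite[Problem 17.4]{Wtour}.

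Mirzakhani and Wright answered the question in rank $g$ \cite{MW}, and Apisa and Wright in rank at least $g/2+1$ \cite{AWhigh}. The latter bound is the point above which the Riemann--Hurwitz formula excludes translation covers. Below it, a proof must discover a covering map whose degree is not known in advance. We do this for ranks as low as a power $g^{1-\delta}$ of the genus, in strata whose number of zeros is not too large.

\head{Statement of main results.} A \emph{quadratic double} is the locus of holonomy double covers of the surfaces in a component of a stratum of quadratic differentials. We allow it to carry a set of marked points that is invariant under the holonomy involution and otherwise unconstrained. Let $\cN$ be a quadratic double or a component of a stratum of Abelian differentials, possibly with marked points, and let $d\geq 1$. Consider the space of degree $d$ translation covers of surfaces in $\cN$ that are branched only over zeros and marked points. An affine invariant submanifold is called \emph{trivial} if it is the closure of a component of such a space.

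\begin{thm}\label{T:main}
There is an absolute constant $\delta>0$ with the following property. In a stratum of genus $g\geq 2$ with at most $g^\delta$ zeros, every affine invariant submanifold of rank at least $g^{1-\delta}$ is trivial.
\end{thm}

In particular, fix $\varepsilon>0$ and $n$. For large $g$, rank at least $\varepsilon g$ forces triviality in all strata with at most $n$ zeros, including the minimal stratum $\cH(2g-2)$. Covers of unbounded degree occur in the range of Theorem \ref{T:main}. We deduce it from the following more precise statement.

\begin{thm}\label{T:precise}
There is an absolute constant $A$ such that an affine invariant submanifold of rank $r$, in a stratum of genus $g$ with $n$ zeros, is trivial whenever
$$r\geq (2ng/r)^A.$$
\end{thm}

The constants are effective, but we have not tried to optimize them. We give two applications, with $\delta$ as in Theorem \ref{T:main}.

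\begin{thm}\label{T:periods}
Let $(X,\omega)$ have genus $g\geq2$ and at most $g^\delta$ zeros. Suppose its absolute periods span a space of dimension at least $2g^{1-\delta}$ over the real algebraic numbers. Then either its orbit is dense in a component of its stratum, or $\omega^2$ is the pullback of a quadratic differential under a map of degree at least two.
\end{thm}

\begin{thm}\label{T:gap}
If $2g-1$ is prime, then no affine invariant submanifold of $\cH(2g-2)$ has rank in the interval $[g^{1-\delta},g/2)$.
\end{thm}

\head{A new source of meromorphic functions.} The proof takes place at a cusp, where most of the horizontal cylinders have become infinite. By work of Filip, the tangent space contains $r$ independent holomorphic one-forms. We expand them in the parameter that reopens a single equivalence class of cylinders. The leading coefficients yield meromorphic functions with three properties. They have low degree, their polar parts are monomials in the flat coordinates of $\omega$, and their values at the other nodes satisfy linear relations. We show that so many relations can hold only if they come from a covering map.

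\head{Relation to previous results.} Orbit closures of rank at least two have been classified in genus two \cite{Mc}, in genus three (see \cite{ANg} and the references there), and in hyperelliptic components \cite{Ap}. There are only finitely many in each stratum \cite{EFW}. The theorems of \cite{MW,AWhigh} hold with any number of zeros, so ours does not contain them. Their proofs induct through the boundary and start from genus two, whereas ours uses no induction on genus. Yang has recently proved an inequality between rank and rel that is strongest when most zeros are simple \cite{Yang}, which is the opposite regime to ours.

Several of our tools have precedents. Hodge theory was used at cusps of Teichm\"uller curves in \cite{Mo,BM}, and together with plumbing expansions in \cite{ANo}. Canonical quotients of translation surfaces were constructed in \cite{Mo,AWmarked}, and Lemma \ref{L:sym} is a version for forms with poles. The use of a horizontally periodic surface with generic periods comes from \cite{MW}. The Wronskian in Section \ref{S:key} is a standard device for vanishing sums in function fields, as in \cite{BrM}.

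\head{Outline of the paper.} Section \ref{S:back} collects the results we quote. Section \ref{S:prep} divides the surface by its symmetries, and finds a connected degeneration $Z$ that acquires no new ones. Section \ref{S:proof} constructs the functions described above, shows that almost every class of cylinders is a single cylinder up to an involution, and then rules out any remaining linear equation on periods. It relies on Proposition \ref{P:key}, which is proved in Section \ref{S:key}. Section \ref{S:app} deduces Theorems \ref{T:main}, \ref{T:periods} and \ref{T:gap}.

\head{Open problems.} We need a cusp at which nearly all classes of cylinders can be pinched without disconnecting the surface. Double covers of the principal stratum of quadratic differentials have no such cusp, so our method does not reach strata with many zeros.

\begin{quest}
Does Theorem \ref{T:main} hold with no bound on the number of zeros?
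\end{quest}

\begin{quest}
Is there a constant $r_0$ such that, for all $g$, every affine invariant submanifold of $\cH(2g-2)$ of rank at least $r_0$ is trivial?
\end{quest}

\section{Background and notation}\label{S:back}

\head{Definitions.} Let $\cM$ be an affine invariant submanifold and let $(X,\omega)\in\cM$. Write $\Sigma$ for the set of zeros and marked points, $T\subset H^1(X,\Sigma)$ for the tangent space, and $p:H^1(X,\Sigma)\to H^1(X)$ for the projection. Cohomology has complex coefficients. The rank is $r=\frac12\dim p(T)$. A holomorphic one-form defines a relative class by integration, and a closed curve $\gamma\subset X\setminus\Sigma$ defines a relative class $\gamma^*$ by intersection.

\begin{thm}\label{T:structure}
The tangent space has the following properties.
\begin{enumerate}
\item $T$ is defined over $\overline{\bQ}\cap\bR$ \cite{Wfield}.
\item $p(T)$ is symplectic \cite{AEM}.
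\item The holomorphic one-forms whose relative classes lie in $T$ form a space of dimension $r$ \cite{Fi1,Fi2}.
\end{enumerate}
\end{thm}

In (3), the statement for absolute classes is in \cite{Fi2}. The relative statement follows from \cite[Theorem 4.2]{Fi1}, and the deduction is written out in \cite[Section 2]{Yang}.

Call $(X,\omega)$ \emph{generic} if no nonzero functional on $T$ with real algebraic coefficients vanishes on $\Re\omega$. By (1), a generic surface has dense orbit in $\cM$. Any surface can be made generic by a small change in the real parts of its periods, and such a change preserves horizontal periodicity.

\head{Cylinder deformations.} Two cylinders are in the same \emph{class} if they stay parallel on all nearby surfaces in $\cM$. Equivalently, their core curves are proportional as functionals on $T$. We use two results of Wright \cite{Wcyl}.

\begin{thm}\label{T:cyl}
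\begin{enumerate}
\item $\cM$ contains a horizontally periodic surface whose horizontal core curves span an $r$-dimensional subspace of $T^*$.
\item Shearing or vertically stretching all cylinders of a horizontal class by the same amount gives a surface in $\cM$. In particular $\sum h_i\gamma_i^*\in T$, where the sum is over the class, $h_i$ is the height, and the core curve $\gamma_i$ is oriented to have positive period.
\end{enumerate}
\end{thm}

Theorems \ref{T:structure} and \ref{T:cyl} also hold with marked points, as one sees by passing to a cover branched over them.

\head{Algebraic curves.} We use the following classical facts.

Let $X_q$ be obtained by plumbing the nodes of a nodal curve $X_0$. Let $\cA$ be a Lagrangian subspace of the real homology of the smooth fiber that contains the vanishing cycles. Then there is a unique section of the dualizing sheaf of $X_q$ with prescribed periods on $\cA$. Away from the nodes it depends holomorphically on $q$, including at $q=0$ \cite{Fay,HN}.

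Let $U$ be an $L$-dimensional space of sections of a line bundle of degree $e$ on a curve of genus $h$. The ramification weights $w(x)\geq0$ of $U$ sum to $Le+L(L-1)(h-1)$, and a nonzero element of $U$ vanishes at $x$ to order at most $L-1+w(x)$ \cite[Chapter I]{ACGH}.

Finally, the degrees of the irreducible components of a linear section of a projective variety sum to at most the degree of the variety \cite[Example 12.3.1]{Fu}. We refer to this as B\'ezout's theorem.

\section{Preparation for the proof of Theorem \ref{T:precise}}\label{S:prep}

Let $\cM$ have rank $r\geq2$, with marked points allowed. Fix a generic $(X,\omega)\in\cM$ as in Theorem \ref{T:cyl}(1). We index its horizontal cylinders by $i$ and their classes by $j$ or $k$. Cylinder $i$ has circumference $c_i$, height $h_i$ and core curve $\gamma_i$.

For $v\in T$, the number $t_j(v)=v(\gamma_i)/c_i$ is the same for all $i$ in class $j$. Set $u_j=\sum h_i\gamma_i^*\in T$, summed over the class. On $p(T)$, the symplectic pairing with $p(u_j)$ is a nonzero multiple of $t_j$. The $t_j$ span a space of dimension $r$. Hence there are at least $r$ classes, and the $p(u_j)$ span a Lagrangian subspace $\Lambda\subset p(T)$, which is the common kernel of the $t_j$.

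Fix a Lagrangian $\cA\subset H_1(X,\bR)$ containing all the $\gamma_i$. The restriction of $p(T)$ to $\cA$ has kernel $\Lambda$, so its image $E$ has dimension $r$. A holomorphic form is determined by its $\cA$-periods. So Theorem \ref{T:structure}(3) says that \emph{every holomorphic form with $\cA$-periods in $E$ lies in $T$}. The same is true after any classes are stretched.

\head{Pinching.} Let $I$ be a nonempty set of classes. The classes not in $I$, and their cylinders, will be called \emph{pinched}. We say $I$ is \emph{admissible} if the pinched core curves together do not separate $X$.

\begin{lem}\label{L:pinched}
Let $I$ be admissible.
\begin{enumerate}
\item There are at most $g$ pinched cylinders, and the $t_j$ with $j\notin I$ are linearly independent.
\item If a sum $\sum b_i\gamma_i^*$ over pinched cylinders projects into $p(T)$, then $b_i/h_i$ is constant on each pinched class.
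\item The moduli of the cylinders in a pinched class are commensurable.
\end{enumerate}
\end{lem}

\begin{proof}
The pinched core curves are independent in $H_1(X)$. So there are at most $g$ of them, and the $p(u_j)$ with $j\notin I$ are independent. This gives (1). In (2), pairing with the given class is a combination of the $t_j$ with $j\notin I$. As $p(T)$ is symplectic, the class is a combination of the corresponding $p(u_j)$. For (3), the closure of the shear flow in the class is a torus in $\cM$, whose dimension is that of the $\bQ$-span of the moduli. By (2) this dimension is one.
\end{proof}

Cut $X$ along the pinched core curves, extend each half cylinder to infinity, and add a point at infinity. This gives a connected compact Riemann surface $Z_I$. The two points $x_i^\pm$ coming from cylinder $i$ are its \emph{ends}. Near them are flat coordinates $z_i^\pm$, in which
$$\omega=\pm\frac{c_i}{2\pi\sqrt{-1}}\frac{dz_i^\pm}{z_i^\pm}.$$
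We write just $z$ when the end is understood. If $I$ contains every class, then $Z_I=X$.

For each pinched class, let the $m_i$ be the coprime positive integers proportional to the moduli. For $q=(q_j)_{j\notin I}$, let $X_q$ be obtained from $Z_I$ by the plumbing
$$z_i^+z_i^-=q_j^{m_i}\qquad (i\text{ in class }j).$$
We normalize the arguments of the $z_i^\pm$ so that, when all $q_j\in(0,1)$, the surface $X_q$ is $X$ with the pinched classes stretched. It then lies in $\cM$.

For $v\in E$, let $\alpha_v(q)$ be the form on $X_q$ with $\cA$-periods $v$, and set
$$V=\{\alpha_v(0):v\in E\}.$$
This is an $r$-dimensional space of forms on $Z_I$, and it contains $\omega$. Its elements are sections of $K_{Z_I}(\text{ends})$, a line bundle of degree $2g-2$. The residue of $\alpha_v(0)$ at $x_i^\pm$ is $\pm c_it_j(v)/2\pi\sqrt{-1}$.

Let $\beta$ be a holomorphic form on the complement of small discs around the ends, with opposite residues at $x_i^+$ and $x_i^-$. Around an end $x$, a primitive of $\beta$ is a multiple of $\log z$ plus a Laurent series
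$$\sum_{n\in\bZ}\beta_n(x)z^n.$$
We define $\Pi(\beta)\in H^1(X,\Sigma)$ as follows. Make a relative cycle cross each pinched cylinder along the segment where $z_i^\pm$ are positive, so that it becomes a union of arcs in $Z_I$. Integrate $\beta$ over these arcs, taking the value of a primitive at an end to be its constant term. On cycles that avoid the pinched core curves, $\Pi(\beta)$ is the usual period.

\begin{lem}\label{L:Pi}
$\Pi(\alpha_v(q))\in T$ for all $v\in E$ and all $q$ near $0$.
\end{lem}

\begin{proof}
Suppose first that all $q_j>0$, so the class of $\alpha_v(q)$ on $X_q$ lies in $T$. Across the neck of cylinder $i$, the constant term of a primitive changes by the residue times $\log q_j^{m_i}$. On each class $c_im_i$ is proportional to $h_i$. So the class of $\alpha_v(q)$ differs from $\Pi(\alpha_v(q))$ by a combination of the $u_j$. The general case follows because $\Pi(\alpha_v(q))$ is holomorphic in $q$.
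\end{proof}

\head{Symmetries.} Consider an irreducible curve in $Z_I\times Z_I$ that dominates both factors, and let $a,b$ be the projections from its normalization. We call the curve a \emph{symmetry} if $a^*\omega=\kappa\, b^*\omega$ for a real constant $\kappa$.

\begin{lem}\label{L:sym}
Every symmetry has $\kappa=\pm1$, and satisfies $a^*\alpha=\kappa\, b^*\alpha$ for all $\alpha\in V$. The symmetries together define an equivalence relation $R_I$ on $Z_I$, with at most $4g/r$ points in each equivalence class. They preserve the region covered by each class of cylinders, and they persist when a class in $I$ is stretched.
\end{lem}

\begin{proof}
The ends have the same preimage under $a$ and under $b$. Remove the ends and this preimage. Both maps are then onto in rational homology, so multiplication by $\kappa$ preserves the $\bQ$-span of the periods of $\omega$. Hence $\kappa$ is algebraic. For any loop $\ell$, the functional $a_*\ell-\kappa b_*\ell$ kills $\Re\omega$, so by genericity it kills $T$. By Lemma \ref{L:Pi}, $a^*\alpha-\kappa b^*\alpha$ has no periods. It has at most simple poles, so it is zero.

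Related points therefore have the same image under the map to $\mathbb{P}^{r-1}$ defined by $V$. The image curve has degree at least $r-1$, so this map has degree at most $(2g-2)/(r-1)\leq4g/r$ onto its image. In particular there are finitely many symmetries. The transpose of a symmetry is a symmetry, and a composite of two is a union of symmetries. So they define an equivalence relation, and the constants $\kappa$ form a finite subgroup of $\bR^\times$.

A symmetry relates closed horizontal leaves of commensurable lengths. By genericity such leaves belong to the same class. The Beltrami differential that stretches a class thus has the same pullback under $a$ and $b$, which gives the last claim.
\end{proof}

Note that stretching does not change $\Re\omega$, so it preserves genericity.

\begin{lem}\label{L:reduce}
To prove Theorem \ref{T:precise}, it suffices to show, for some absolute constant $A$, that Assumption \ref{A:main} below implies $T=T_{\max}$.
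\end{lem}

\begin{ass}\label{A:main}
For some $B\geq2$ we have $|\Sigma|\leq B$, $g\leq Br$ and $r\geq B^A$. The only symmetries of $X$ are the diagonal and possibly the graph of an involution $\sigma$, with $\sigma^*\omega=-\omega$ and $\sigma(\Sigma)=\Sigma$.
\end{ass}

Here $T_{\max}$ is the $-1$ eigenspace of $\sigma$ on $H^1(X,\Sigma)$ if $\sigma$ exists, and is all of $H^1(X,\Sigma)$ otherwise. In both cases $T\subset T_{\max}$. We say \emph{odd} for anti-invariant under $\sigma$. Statements about $\sigma$ are to be ignored when it does not exist.

\begin{proof}[Proof of Lemma \ref{L:reduce}]
Let $\cM$ be as in Theorem \ref{T:precise}, and put $B=2ng/r$. Dividing $X$ by the symmetries with $\kappa=1$ gives a translation cover $\pi:X\to Y$. The only symmetries of $Y$ are the diagonal and possibly an involution $\sigma$. The forms in $V$ descend to $Y$, so $Y$ has genus at least two. Mark the set $\Sigma_Y=\pi(\Sigma)\cup\sigma\pi(\Sigma)$. It contains all zeros and branch points, and has at most $2n\leq B$ elements. Let $\cN$ be the orbit closure of the marked surface $Y$.

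The covers of surfaces in $\cN$ of the same type as $\pi$ form a finite cover of $\cN$, and the orbit of $\pi$ is dense in a component of it. So $\cM$ is the closure of that component, and $\pi^*$ maps $T\cN$ into $T$. This map is injective. Indeed, a class in its kernel vanishes on $H_1(Y,\pi(\Sigma))$, hence also on $H_1(Y,\sigma\pi(\Sigma))$, and both sets contain the zeros of $Y$. The image is defined over $\overline{\bQ}\cap\bR$ and contains $\Re\omega$, so it is all of $T$.

Thus $\cN$ has rank $r$, and $Y$ is a generic surface as in Theorem \ref{T:cyl}(1) that satisfies Assumption \ref{A:main}. If $T\cN=T_{\max}$, then $\cN$ is a component of a stratum or a quadratic double, and so $\cM$ is trivial.
\end{proof}

From now on Assumption \ref{A:main} is in force. We choose $\cA$ to be $\sigma$-invariant, by extending the span of the core curves separately in each eigenspace.

\begin{prop}\label{P:setup}
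There is an admissible set $I$ with $|I|\leq5B$ such that the only symmetries of $Z_I$ are the diagonal and the graph of $\sigma$.
\end{prop}

\begin{proof}
Each component of the complement of all the core curves meets $\Sigma$. A spanning tree of the dual graph therefore gives an admissible set $I_0$ with $|I_0|\leq B$. Fix a general point $x$ in a cylinder of a class in $I_0$. For $I\supset I_0$, let $S_I$ be the set of germs at $x$ of the local isometries defined by the symmetries of $Z_I$. By Lemma \ref{L:sym}, $|S_I|\leq4B$, and these germs take values in the same class as $x$. Moreover $S_I$ is unchanged when a class in $I\setminus I_0$ is stretched. We may thus compare the sets $S_I$ as sets of germs on $X$.

We first show $S_{I\cup\{j\}}\subset S_I$. A germ $\psi\in S_{I\cup\{j\}}$ satisfies $\psi^*\alpha_v(q)=\pm\alpha_v(q)$ when $q_j>0$ and the other coordinates of $q$ vanish. Letting $q_j\to0$ gives $\psi^*\alpha=\pm\alpha$ on $Z_I$ for all $\alpha\in V$. So $\psi$ preserves a nonconstant ratio of two such forms. Its graph therefore lies on an algebraic curve, which is a symmetry.

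After adding at most $4B$ classes to $I_0$, we reach a set $I$ with $S_{I\cup\{j\}}=S_I$ for every $j$. It remains to show that every germ in $S_I$ comes from a symmetry of $X$.

The differential $\omega^2$ descends to $Z_I/R_I$. Remove a half-infinite flat cylinder around each of its double poles, and let $K\subset Z_I$ be the preimage of what is left. Then $K$ is the complement of a disc around each end, and it is saturated for $R_I$. Choose all $q_j>0$ so small that $K$ embeds in $X_q$. It then also embeds in each $Z_{I\cup\{j\}}$, with class $j$ stretched according to $q_j$. Let $K_j$ be the union of the necks of class $j$ outside $K$.

As $K$ is connected, each branch of $R_I$ over $K$ is the analytic continuation of a germ in $S_I$. So it is a branch of $R_{I\cup\{j\}}$. The latter relation has no other branches over $K$, because $|S_{I\cup\{j\}}|=|S_I|$. Hence $K$ is saturated for $R_{I\cup\{j\}}$. So is $K_j$, since symmetries preserve classes.

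Now $X_q$ is the union of the sets $K\cup K_j$, and the relations $R_{I\cup\{j\}}$ on these sets agree on $K$. They glue to a compact analytic curve in $X_q\times X_q$ on which the two pullbacks of $\omega^2$ agree. So each germ in $S_I$ comes from a symmetry of $X_q$, and hence of $X$.
\end{proof}

\section{Proof of Theorem \ref{T:precise}}\label{S:proof}

Fix $I$ as in Proposition \ref{P:setup}, and write $Z=Z_I$. We call a quantity \emph{small} if it is at most $B^{A'}$, for an absolute constant $A'$ that does not depend on $A$. Only finitely many such bounds will occur. We take $A$ large enough that $r$, and hence $g$, exceeds all of them. Set
$$N=\lceil10^5B\rceil,\qquad L=\lceil32BN\rceil .$$

\head{Functions with monomial poles.} Suppose that $0\neq\alpha\in V$ has no residue at the pinched class $j$. Define
$$\nu_j(\alpha)=\min\{m_in:\ i\text{ in class }j,\ n\geq1,\ \alpha_n(x_i^+)\neq0\text{ or }\alpha_n(x_i^-)\neq0\}.$$

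\begin{lem}\label{L:pure}
For each integer $1\leq\nu\leq\nu_j(\alpha)$ there is an odd meromorphic form $\beta$ on $Z$ with zero $\cA$-periods and $\Pi(\beta)\in T$, whose primitive has only the following poles. For each $i$ in class $j$ with $m_i\mid\nu$, the polar part at $x_i^\pm$ is
$$\alpha_{\nu/m_i}(x_i^\mp)\,z^{-\nu/m_i}.$$
\end{lem}

\begin{proof}
Write $\alpha=\alpha_v(0)$. Set $q_k=0$ for $k\neq j$, and expand
$$\alpha_v(q)=\sum_{\mu\geq0}q_j^\mu\beta^{(\mu)}.$$
For $\mu\geq1$, the form $\beta^{(\mu)}$ is odd and has zero $\cA$-periods, so in particular it has no residues. It is holomorphic away from the ends of class $j$. By Lemma \ref{L:Pi}, $\Pi(\beta^{(\mu)})\in T$.

Comparing the two Laurent expansions of $\alpha_v(q)$ in the neck $z_i^+z_i^-=q_j^{m_i}$ gives
$$\beta^{(\mu)}_{-n}(x_i^\pm)=\beta^{(\mu-m_in)}_n(x_i^\mp)\qquad(n\geq1),$$
where forms with a negative superscript are zero. Suppose $\beta^{(1)},\dots,\beta^{(\mu-1)}$ vanish. The right side is then $\alpha_n(x_i^\mp)$ if $m_in=\mu$, and is zero otherwise. If $\mu<\nu$, this shows that $\beta^{(\mu)}$ is holomorphic, and hence zero. By induction, $\beta=\beta^{(\nu)}$ has the required poles.
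\end{proof}

\begin{lem}\label{L:functions}
There are disjoint sets $J$ and $J_0$ of pinched classes, with $|J|\geq r/4$ and $|J_0|\leq5B$, whose classes each have at most $8B$ cylinders. For each $j\in J$ there are an end $x_j$ of class $j$, and meromorphic functions $f_{j,\nu}$ for seven distinct positive integers $\nu$, with the following properties.
\begin{enumerate}
\item $f_{j,\nu}$ is odd, has small degree, and has poles only at ends of classes in $\{j\}\cup J_0$.
\item At each end $x_i^\pm$ of class $j$, the polar part of $f_{j,\nu}$ is a constant multiple of $z^{-\nu/m_i}$, the constant being zero unless $m_i\mid\nu$. At $x_j$ there is a pole of order at least $N$.
\item On each pinched class outside $\{j\}\cup J_0$, the quantity
$$\frac{f_{j,\nu}(x_i^+)-f_{j,\nu}(x_i^-)}{h_i}$$
does not depend on $i$.
\end{enumerate}
\end{lem}

\begin{proof}
There are at least $r-5B$ pinched classes. Set aside $L$ of them. By Lemma \ref{L:pinched}(1), there is an $L$-dimensional subspace $U\subset V$ whose elements have no residues at the remaining classes. The ramification weights of $U$ sum to at most $3L^2g\leq3L^2Br$, and there are at most $Br$ pinched cylinders. Call a remaining class \emph{good} if it has at most $8B$ cylinders and its ends have total weight at most $24L^2B$. Each condition fails for at most $r/8$ classes, so at least $r/2$ classes are good.

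Let $j$ be good. Choose a basis of $U$ adapted to the filtration by $\nu_j$, and apply Lemma \ref{L:pure} to each basis element $\alpha$, with $\nu=\nu_j(\alpha)$. The $L$ resulting polar parts are linearly independent. As a section of $K_Z(\text{ends})$, the form $\alpha$ vanishes at $x_i^\pm$ to order at least $\nu/m_i$. So each polar part has degree at most $16BL+24L^2B$, which is small.

By independence, at least $L$ pairs (end, pole order) occur in these polar parts. The class has at most $16B$ ends, so some end $x_j$ carries at least $2N$ different pole orders. Choose seven of the forms whose primitives have distinct pole orders at $x_j$, all at least $N$. They have distinct values of $\nu$, and we call them $\beta_{j,\nu}$.

The class $p(\Pi(\beta_{j,\nu}))$ vanishes on all core curves, so it lies in $\Lambda$. For pinched $k$, the class $p(u_k)$ vanishes on cycles in $Z$. Hence the period vectors on $Z$ of all the $\beta_{j,\nu}$ span a space of dimension at most $|I|\leq5B$. Choose at most $5B$ of these forms whose periods span that space. Let $J_0$ be the set of their classes, and let $J$ consist of the other good classes. For $j\in J$, subtract from $\beta_{j,\nu}$ a combination of the chosen forms to make it exact, and let $f_{j,\nu}$ be the odd primitive. Properties (1) and (2) follow.

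Finally, $\Pi(df_{j,\nu})\in T$. Up to sign, its absolute class is that of $\sum b_i\gamma_i^*$, where $b_i$ is the difference of the constant terms of $f_{j,\nu}$ at $x_i^+$ and $x_i^-$. Lemma \ref{L:pinched}(2) gives (3).
\end{proof}

\head{Linear relations.} For $J'\subset J$, let $\cF(J')$ be the set of functions $f_{j,\nu}$ with $j\in J'$. The next statement says that a linear relation among the values of these functions can move in a family only for an obvious reason. Its proof is in Section \ref{S:key}.

\begin{prop}\label{P:key}
Let $J'\subset J$ have at least $r/10$ elements, and let $C$ be a compact connected Riemann surface. Let $a_1,\dots,a_l:C\to Z$ be holomorphic maps, with $l\leq4$ and with maximal degree $d\geq1$. Assume that no constant $a_i$ takes its value at a pole of a function in $\cF(J')$. Let $\lambda_1,\dots,\lambda_l$ be nonzero meromorphic functions on $C$. Assume that $d$ and the degrees of the $\lambda_i$ are small, and that $C$ has genus at most $4gd$. If
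$$\sum_{i=1}^l\lambda_i\cdot(f\circ a_i)=0\quad\text{for all }f\in\cF(J'),$$
then $a_{i'}=a_i$ or $a_{i'}=\sigma\circ a_i$ for some $i\neq i'$.
\end{prop}

\begin{lem}\label{L:genus}
$Z$ has small genus.
\end{lem}

\begin{proof}
Let $\Delta$ be a small bound for the degrees of the functions in $\cF(J)$, and fix $f_0\in\cF(J)$. We claim that $\cF(J)$ generates the function field of $Z$. If not, the curve $f_0(x)=f_0(x')$ has a component other than the diagonal on which $f(x)=f(x')$ for all $f\in\cF(J)$. Let $C$ be its normalization. The projections $a_1,a_2$ have maximal degree $d\leq\Delta$. The ramification divisor of $a_1$ is supported over ramification points of $f_0$ under $a_2$, and has degree at most $d$ times the total ramification of $f_0$. So
$$2g(C)-2\leq d\,(2g(Z)-2)+d\,(2g(Z)-2+2\Delta)\leq6gd .$$
By Proposition \ref{P:key}, $C$ is the graph of $\sigma$. This is impossible because $f_0$ is odd.

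The function field has degree at most $\Delta$ over $\mathbb{C}(f_0)$, so at most $\Delta$ further elements of $\cF(J)$ generate it. A general linear combination $f_1$ of these has degree at most $\Delta^2$, and generates the field together with $f_0$. Hence $g(Z)\leq\Delta^3$.
\end{proof}

Fix $J'$ as in Proposition \ref{P:key}. For a point $x$ that is not a pole of any function in $\cF(J')$, put $\Phi(x)=(f(x))_{f\in\cF(J')}$. A \emph{circuit} is a set of at most four such points, no two of them exchanged by $\sigma$, whose images under $\Phi$ are minimally linearly dependent.

\begin{lem}\label{L:circuits}
The number of circuits is small.
\end{lem}

\begin{proof}
Fix $l\leq4$. The locus of dependent $l$-tuples is defined by the vanishing of $l\times l$ minors. Each minor is a section of $\cL^{\boxtimes l}$ on $Z^l$, for some line bundle $\cL$ of small degree. By Lemma \ref{L:genus}, there is one very ample bundle $\cL_0$ of small degree such that all the bundles $\cL_0\otimes\cL^{-1}$ are base point free. Away from the poles, the locus is therefore a linear section of $Z^l$ in the embedding given by $\cL_0^{\boxtimes l}$. By B\'ezout's theorem its components have small total degree.

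The ordered circuits form a Zariski open subset of this locus. If there are finitely many, they are isolated points and their number is small. Otherwise, cutting a component by general hyperplanes gives an irreducible curve of small degree whose general point is a circuit. Its normalization $C$ has small genus, and the projections $a_i:C\to Z$ have small degree. Cramer's rule gives a relation as in Proposition \ref{P:key}. The coefficients $\lambda_i$ are minors, so they have small degree, and they are nonzero by minimality. The conclusion of that proposition contradicts the definition of a circuit.
\end{proof}

Call a pinched class \emph{reduced} if it consists of one cylinder, or of two cylinders exchanged by $\sigma$.

\begin{lem}\label{L:reduced}
The total number of cylinders in pinched classes that are not reduced is small.
\end{lem}

\begin{proof}
The classes in $J_0$ contribute a small amount. Split $J$ into two parts, each with at least $r/10$ elements. Every class lies outside one of them. So it suffices to count cylinders in classes outside $J'\cup J_0$, where $J'$ is one of the parts.

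Take two cylinders $i\neq i'$ in such a class, not exchanged by $\sigma$. Lemma \ref{L:functions}(3) gives
$$\frac{\Phi(x_i^+)-\Phi(x_i^-)}{h_i}=\frac{\Phi(x_{i'}^+)-\Phi(x_{i'}^-)}{h_{i'}}.$$
If $\sigma$ preserves one of these cylinders, it exchanges its ends, and we substitute $\Phi(x^-)=-\Phi(x^+)$. In every case we obtain a nontrivial relation among at most four ends, no two of them exchanged by $\sigma$. So one of the two cylinders has an end in a circuit.

Thus in a class that is not reduced, at least one cylinder has an end in a circuit, and at most two do not. Lemma \ref{L:circuits} completes the proof.
\end{proof}

\head{The remaining equations.} Suppose, for a contradiction, that $T\neq T_{\max}$. Write $\alpha(x)$ for the value of $\alpha/dz$ at an end $x$ where the form $\alpha$ is regular.

\begin{lem}\label{L:eta}
There is a nonzero odd meromorphic form $\eta$ on $Z$, with a small number of zeros and poles, that is regular at the ends of reduced classes and has the following property. If cylinder $i$ lies in a reduced class $j$, and $\alpha\in V$ has no residue at that class, then
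$$\alpha(x_i^+)\,\eta(x_i^-)+\alpha(x_i^-)\,\eta(x_i^+)=0.$$
\end{lem}

\begin{proof}
The odd classes in $H_1(X,\Sigma;\bR)$ that annihilate $T$ form a nonzero subspace. If it consists of absolute classes, then it is symplectic, because $p(T)$ is. In any case it contains a class $\xi\notin\cA$.

We have $\xi\cdot\gamma_i=0$ for every cylinder in a reduced class. Indeed, $\xi$ annihilates $u_j$, and an odd class has the same intersection number with two core curves that are exchanged by $\sigma$ up to orientation. Cutting $\xi$ along the pinched core curves gives a chain $\xi'$ on $Z$. Its boundary is supported on $\Sigma$ and on the ends of classes that are not reduced.

Let $\Omega(x,y)$ be the symmetric bidifferential on $Z$ with a double pole on the diagonal, normalized to have zero periods on the image of $\cA$ in $H_1(Z,\bR)$ \cite{Fay}. Put
$$\eta(y)=\int_{\xi'}\Omega(\cdot,y).$$
This form is odd, and has simple poles exactly on $\partial\xi'$. If $\partial\xi'=0$, its $\cA$-periods are proportional to the intersection numbers with $\xi$, which are not all zero. So $\eta\neq0$. By Lemmas \ref{L:genus} and \ref{L:reduced}, it has a small number of poles and zeros.

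In a reduced class all $m_i$ equal $1$. The form given by Lemma \ref{L:pure} with $\nu=1$ is therefore
$$\beta=-\sum_i\big(\alpha(x_i^-)\,\Omega(\cdot,x_i^+)+\alpha(x_i^+)\,\Omega(\cdot,x_i^-)\big),$$
where the sum is over the class. Since $\Pi(\beta)\in T$, we have $\int_{\xi'}\beta=0$. This is the required identity, summed over the class. If the class has two cylinders, they contribute equally, because $\alpha$ and $\eta$ are odd and $\sigma$ respects the plumbing.
\end{proof}

At least $r/2$ pinched classes are reduced and have $\eta\neq0$ at their ends. Choose one cylinder in each. For the resulting pairs of ends,
\begin{equation}\label{E:anti}
\frac{\alpha}{\eta}(x_i^+)=-\frac{\alpha}{\eta}(x_i^-)
\end{equation}
whenever $\alpha\in V$ has no residue at the class.

By Lemma \ref{L:pinched}(1), $V$ has a basis that consists of forms with no residues, together with one form $\alpha^k$ for each pinched class $k$, having residues exactly at that class. By Lemma \ref{L:reduced}, each basis element $\alpha$ has a small number of poles, so $\alpha/\eta$ has small degree. Choose one for which $\phi=\alpha/\eta$ is nonconstant.

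The curve $\phi(x)=-\phi(x')$ in $Z\times Z$ has small bidegree, and contains all but at most one of our pairs. So some component contains at least $r/s$ of the pairs, with $s$ small. Let $C$ be its normalization, with projections $a$ and $b$. These are nonconstant of small degree, and $C$ has small genus.

For each basis element $\alpha$, the function $(\alpha/\eta)\circ a+(\alpha/\eta)\circ b$ has small degree. By \eqref{E:anti} it vanishes at all but at most one of the pairs on $C$, so it is identically zero. Hence
\begin{equation}\label{E:theta}
a^*\alpha=\theta\,b^*\alpha\quad\text{for all }\alpha\in V,\qquad\text{where }\theta=-\frac{a^*\eta}{b^*\eta}.
\end{equation}
The function $\theta$ has small degree. For all but a small number of reduced classes $k$, there is a point $u\in C$ such that $a(u)$ is an end of class $k$, the maps $a$ and $b$ are unramified at $u$, and $\theta(u)\neq0,\infty$. Apply \eqref{E:theta} to $\alpha^k$. Then $b(u)$ is also an end of class $k$. All residues of $\alpha^k$ agree up to sign, so $\theta(u)=\pm1$. There are too many such points for $\theta^2$ to be nonconstant, and so $\theta=\pm1$.

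Since $\omega\in V$, the curve $C$ is a symmetry of $Z$. By Proposition \ref{P:setup} it is the diagonal or the graph of $\sigma$. But $\phi$ is a ratio of odd forms, so $\phi\circ a=\phi\circ b$. As also $\phi\circ a=-\phi\circ b$, we get $\phi=0$, a contradiction.

Thus $T=T_{\max}$, and Theorem \ref{T:precise} follows from Lemma \ref{L:reduce}. \qed

\section{Proof of Proposition \ref{P:key}}\label{S:key}

We show that two of the forms $a_i^*\omega$ are proportional to high order at many points, and then that they are proportional everywhere. Number the maps so that $a_1$ has degree $d$.

Call $u\in C$ \emph{exceptional} if it is a zero or pole of some $\lambda_i$, or if some nonconstant $a_i$ sends it to an end of a class in $J_0$. The number of exceptional points is small. So for at least $r/20$ classes $j\in J'$, the fiber $a_1^{-1}(x_j)$ contains no exceptional point.

\begin{lem}\label{L:wronskian}
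Let $u$ be a point of such a fiber, and let $e$ be the local degree of $a_1$ at $u$. There are nonconstant maps $a_i,a_{i'}$, with $i\neq i'$, such that near $u$ the function $a_i^*\omega/a_{i'}^*\omega$ differs from a real constant by a function vanishing at $u$ to order at least $eN/6$.
\end{lem}

\begin{proof}
Renumber the other maps so that $a_1,\dots,a_s$ are the nonconstant ones that send $u$ to an end of class $j$. For $i\leq s$, let $\zeta_i$ be the pullback under $a_i$ of the flat coordinate at $a_i(u)$, and let $\mu_i$ be the integer $m$ attached to the corresponding cylinder. Let $w$ be a local coordinate centered at $u$, and put
$$D=w\frac{d}{dw},\qquad\varphi_i=\frac{D\zeta_i}{\mu_i\zeta_i},\qquad y_i=\lambda_i\,\zeta_i^{-\nu/\mu_i}.$$
To define the powers we work in a sector at $u$. The function $\varphi_i$ is holomorphic and nonzero at $u$, and $\varphi_i/\varphi_{i'}$ is a nonzero real multiple of $a_i^*\omega/a_{i'}^*\omega$.

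The function $D\lambda_i/\lambda_i$ is holomorphic at $u$. So $D^ny_i/y_i$ is a polynomial in $\nu$ of degree $n$, with holomorphic coefficients and leading coefficient $(-\varphi_i)^n$. Hence
$$\det(D^ny_i)_{0\leq n<s,\ 1\leq i\leq s}=W(\nu,w)\,y_1\cdots y_s,$$
where $W$ is a polynomial in $\nu$ of degree at most $s(s-1)/2\leq6$, with coefficients holomorphic in $w$. The coefficient of $\nu^{s(s-1)/2}$ is the Vandermonde product
$$\pm\prod_{i<i'\leq s}(\varphi_i-\varphi_{i'}).$$

Let $\nu$ be one of the seven values belonging to $j$, and apply the given relation to $f_{j,\nu}$. By Lemma \ref{L:functions}, there are constants $P_i$, with $P_1\neq0$, such that $\sum_{i\leq s}P_iy_i$ is holomorphic at $u$. Substituting this sum for $y_1$ shows that the determinant is $O(|y_2\cdots y_s|)$. Therefore
$$W(\nu,w)=O(|y_1|^{-1})=O(|w|^{eN}).$$
This holds for seven values of $\nu$, so every coefficient of $W$ vanishes at $u$ to order at least $eN$. In particular $s\geq2$, and one of the at most six factors $\varphi_i-\varphi_{i'}$ vanishes to order at least $eN/6$.
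\end{proof}

\begin{proof}[Proof of Proposition \ref{P:key}]
The local degrees $e$ at the points covered by Lemma \ref{L:wronskian} sum to at least $dr/20$. There are at most six pairs $\{i,i'\}$. So a single pair occurs at a set of points whose local degrees sum to at least $dr/120$. Put $\theta=a_i^*\omega/a_{i'}^*\omega$ for this pair, and suppose that $\theta$ is nonconstant. Each of these points contributes at least $eN/6-1\geq eN/12$ to the ramification of $\theta$. The total ramification is thus at least
$$\frac{drN}{1440}\geq69\,dBr\geq69\,gd.$$

On the other hand, $\omega$ has at most $2g$ poles on $Z$, all simple. Each of $a_i^*\omega$ and $a_{i'}^*\omega$ therefore has at most $2gd$ poles, and at most $2g(C)+2gd\leq10gd$ zeros. Hence $\deg\theta\leq12gd$. By the Riemann--Hurwitz formula, the total ramification of $\theta$ is
$$2g(C)-2+2\deg\theta\leq32\,gd .$$

This contradiction shows that $\theta$ is constant, and the constant is real by Lemma \ref{L:wronskian}. The image of $(a_i,a_{i'})$ is then a symmetry of $Z$, and Proposition \ref{P:setup} gives the result.
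\end{proof}

\section{Dense orbits and gaps in rank}\label{S:app}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $\delta_0=1/(2A+2)$, and suppose $\delta\leq\delta_0$. If $n\leq g^\delta$ and $r\geq g^{1-\delta}$, then
$$(2ng/r)^A\leq2^Ag^{2A\delta_0}.$$
This is at most $g^{1-\delta_0}\leq r$ as soon as $g^{\delta_0}\geq2^A$, and then Theorem \ref{T:precise} applies. For the finitely many remaining genera, decrease $\delta$ until $g^{1-\delta}>g-1$. In these genera the rank must equal $g$. By \cite[Theorem 1.1]{MW}, a submanifold of rank $g$ is a component of a stratum or a hyperelliptic locus, and the latter is a quadratic double.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:periods}]
Let $r$ be the rank of the orbit closure. By Theorem \ref{T:structure}(1), the absolute periods span a space of dimension at most $2r$ over $\overline{\bQ}\cap\bR$. So $r\geq g^{1-\delta}$, and the orbit closure is trivial. If it is not a component of a stratum, then a dense subset of it consists of covers of half-translation surfaces, of a fixed degree at least two. This is a closed condition, so it holds for $(X,\omega)$.
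\end{proof}

\begin{proof}[Proof of Theorem \ref{T:gap}]
Let $\cM\subset\cH(2g-2)$ have rank at least $g^{1-\delta}>1$. By Theorem \ref{T:main} it is trivial, and arises from degree $d$ covers of surfaces of some genus $h\geq2$. Every preimage of a zero is a zero. So the base has a single zero, over which the cover is totally ramified, and $2g-1=d(2h-1)$. As $2g-1$ is prime, $d=1$.

Thus $\cM$ is either a component of the stratum, of rank $g$, or a quadratic double. In the second case the involution fixes the zero, so the quotient has genus $g'\leq g/2$. The rank is then $g-g'\geq g/2$.
\end{proof}

\end{document}
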